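# Hölder continuity for multi-frequency quasi-periodic Schrödinger operators is generically false and almost surely true

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider Schrödinger operators on $\mathbb Z$ with an analytic potential sampled along a Diophantine translation of $\mathbb T^d$. For $d=1$, the Lyapunov exponent and the integrated density of states are Hölder continuous wherever the exponent is positive. For $d\ge2$ only a weak-Hölder modulus has been known. We show that Hölder continuity fails for every $d\geq 2$ and every Diophantine frequency. For a Baire generic analytic potential, it fails on every interval that meets the part of the spectrum where the exponent is positive. In contrast, for almost every analytic potential both functions are $C^\alpha$ there for all $\alpha<d/2$, and this exponent is optimal. Almost every potential also has exponential large deviation estimates and Anderson localization at the given frequency.

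## 1. Introduction

Fix $d\ge 2$, $r>0$, and $\omega\in\mathbb T^d$ satisfying, for some $c,\tau>0$,
$$\|k\cdot\omega\|\ge c|k|^{-\tau}\qquad(k\in\mathbb Z^d\setminus\{0\}).$$
Here $\|\cdot\|$ is the sup-distance to the integer lattice. Let $\mathcal A$ be the Banach space of real functions on $\mathbb T^d$ that extend holomorphically to $\{|\operatorname{Im}z_i|<r\}$ and continuously to its closure, with the supremum norm on that strip. For $v\in\mathcal A$ define $H_x=H_{v,x}$ on $\ell^2(\mathbb Z)$ by
$$(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+v(x+n\omega)\psi(n).$$
The transfer matrices and the Lyapunov exponent are
$$A_n(x,E)=\prod_{j=n}^{1}\begin{pmatrix}E-v(x+j\omega)&-1\\1&0\end{pmatrix},\qquad L(E)=\lim_{n\to\infty}\frac1n\int\log\|A_n(x,E)\|\,dx .$$
Let $\mu_x$ be the spectral measure of $H_x$ at $\delta_0$. The density of states is $\nu=\int\mu_x\,dx$, and $\mathcal N(E)=\nu((-\infty,E])$. Let $\Sigma$ be the spectrum, which does not depend on $x$, and put
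$$\mathcal O=\{E\in\mathbb R: L(E)>0\}.$$
We add a subscript $v$ when the potential varies.

### Previous results

For one frequency, Goldstein and Schlag [GS1] proved that $L$ and $\mathcal N$ are locally Hölder on $\mathcal O$ under a strong Diophantine condition. See [GS2, HS] for refinements. For $d\ge2$ they obtained only
$$|L(E)-L(E')|+|\mathcal N(E)-\mathcal N(E')|\le C\exp\big(-c\,|\log|E-E'||^{b}\big)\tag{1.1}$$
with some $0<b<1$. The loss comes from the large deviation estimate, whose exceptional set has measure $e^{-n^b}$ rather than $e^{-cn}$; see also [B1].

Duarte and Klein [DK1, DK2] extended the large deviation estimate and the modulus (1.1) to all analytic cocycles with a gap in the Lyapunov spectrum. Powell [P2] included dependence on the frequency. To my knowledge, (1.1) is still the best general bound for $d\ge2$, and it has been open whether it can be improved to Hölder continuity. For small potentials, where $L$ vanishes on $\Sigma$, Hölder continuity holds for every $d$ [HA].

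Absolute continuity of $\nu$ in the positive exponent regime is known in one-frequency settings [GS2, WXYZ]. The multi-frequency localization theorem of Bourgain and Goldstein [BG] removes a set of frequencies that depends on the potential.

### New results

**Theorem A.** *There is a dense $G_\delta$ set $\mathcal R\subset\mathcal A$ with the following property. For $v\in\mathcal R$, for all $E$ in a dense $G_\delta$ subset of $\Sigma\cap\mathcal O$, and for every $\alpha>0$,*
$$\limsup_{E'\to E}\frac{|\mathcal N(E')-\mathcal N(E)|}{|E'-E|^\alpha}=\limsup_{E'\to E}\frac{|L(E')-L(E)|}{|E'-E|^\alpha}=\infty .$$
*In particular, neither $L$ nor $\mathcal N$ is Hölder continuous on any open interval meeting $\Sigma\cap\mathcal O$.*

For nonconstant $v$ and large $\lambda$ one has $\mathcal O_{\lambda v}=\mathbb R$ [B2]. A generic $v$ satisfies $\lambda v\in\mathcal R$ for all $\lambda\in\mathbb N$. So Hölder continuity can fail throughout the spectrum, at arbitrarily large coupling. It follows that the weak-Hölder modulus in [GS1] and in [DK2, Theorem 1.2] cannot be replaced by a Hölder modulus, for any $d\ge 2$ and any Diophantine frequency.

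To state the complementary result, let $\zeta_k,\zeta_k'$ be independent standard normal variables and put
$$\Xi(x)=\sum_{k\in\mathbb Z^d}e^{-4\pi r|k|_1}\big(\zeta_k\cos 2\pi k\cdot x+\zeta_k'\sin2\pi k\cdot x\big).$$
The series converges almost surely in $\mathcal A$. Its law has full support, since trigonometric polynomials are dense.

**Theorem B.** *Let $v_0\in\mathcal A$. Almost surely, $v=v_0+\Xi$ has the following properties.*

*(a) $L$ and $\mathcal N$ lie in the Sobolev space $H^s_{\rm loc}(\mathcal O)$ for all $s<(d+1)/2$. Hence $\nu$ is absolutely continuous on $\mathcal O$, and $L,\mathcal N\in C^\alpha_{\rm loc}(\mathcal O)$ for all $\alpha<d/2$.*

*(b) If $\min\Sigma\in\mathcal O$, then $\mathcal N$ is not $C^\alpha$ near $\min\Sigma$ for any $\alpha>d/2$.*

*(c) For every $\varepsilon>0$ and all large $n$, uniformly for $E$ in compact sets,*
$$\big|\{x:\ |n^{-1}\log\|A_n(x,E)\|-L(E)|>\varepsilon\}\big|\le e^{-\varepsilon n/(4d+13)} .$$

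*(d) For almost every $x$, the spectrum of $H_x$ in $\mathcal O$ is pure point, with exponentially decaying eigenfunctions.*

Since $v_0$ is arbitrary, these properties are prevalent in the sense of [HSY]. We do not determine the best modulus valid for all potentials, and the theorems do not decide any individually specified potential.

### Method

When $d\ge2$, the values of an analytic function at $n$ consecutive orbit points can be prescribed at cost $e^{Cn^\sigma}$ with $\sigma<1$ (Section 3). This cost is negligible compared with the exponential decay supplied by $L>0$. Theorem B follows by probabilistic arguments (Section 4).

For Theorem A we take many localized eigenfunctions with the same energy (Section 5) and place them along a single orbit (Section 6). We then tune their interactions so that an eigenvalue, as a function of $x$, becomes flat to arbitrarily high order (Section 7). This concentrates the density of states (Section 8).

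Several ideas have precedents:

- Chulaevsky [C] randomized the sampling function to obtain Wegner and Minami bounds at strong disorder.
- The second moment computation in Proposition 5 is Kahane's method for Gaussian images of measures [K].
- Resonating two eigenvalues of opposite slopes to produce a critical point is the mechanism of [GS3, HSYa].
- The passage to arbitrary order is inspired by the high-order homoclinic tangencies of [GST]. It is organized like the decimation scheme of [MDH].

## 2. Preliminaries

For $\Lambda\subset\mathbb Z$, let $H_\Lambda(x)$ be the restriction of $H_x$ to $\Lambda$. Put $\Lambda_\ell=[-\ell,\ell]$, and let $\mu_{x,\ell}$ be the spectral measure of $H_{\Lambda_\ell}(x)$ at $\delta_0$.

The *$K$-jet* of $f$ at $y$ is the Taylor polynomial of $f(y+\cdot)$ of degree $K$. For a polynomial $p$, $|p|$ is the sum of the absolute values of its coefficients. Constants may depend on all fixed data, but never on the scales $n,\ell,N$.

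We use the following standard facts. For (S1), (S2), (S4) and (S5), see [DF].

**(S1)** For continuous $F$, $n^{-1}\operatorname{tr}F(H_{[1,n]}(x))\to\int F\,d\nu$ uniformly in $x$. Also $\operatorname{supp}\nu=\Sigma$, and $v\mapsto\nu_v$ is weakly continuous.

**(S2)** The Thouless formula holds: $L(z)=\int\log|z-E|\,d\nu(E)$ for $z\in\mathbb C$.

**(S3)** The map $(v,E)\mapsto L_v(E)$ is continuous [B2, DK2, P1].

**(S4)** The spectral measures of $H_x$ are carried by the energies admitting a nonzero polynomially bounded solution. Eigenvalues of $H_x$, and of its restrictions to intervals, are simple.

**(S5)** If $\mu^t$ is the spectral measure at $\delta_0$ of $H+t\langle\delta_0,\cdot\rangle\delta_0$, then $\int_{\mathbb R}\mu^t(B)\,dt\le|B|$ for Borel sets $B$.

**(S6)** Orbit segments of length $n$ of a Diophantine translation have discrepancy $O(n^{-c})$, by the Erdős–Turán–Koksma inequality.

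**Lemma 1.** *Let $\Lambda$ be finite, $I$ an interval and $X\subset\mathbb T^d$ measurable. Suppose that for each $x\in X$ some unit vector $\varphi$ supported in $\Lambda$ satisfies $\|1_I(H_x)\varphi\|^2\ge\frac12$. Then $\nu(I)\ge|X|/(2|\Lambda|)$.*

*Proof.* The nonnegative function $\operatorname{tr}(1_\Lambda1_I(H_x)1_\Lambda)$ is at least $\frac12$ on $X$. Its integral is $|\Lambda|\nu(I)$. ∎

## 3. Interpolation along orbits

For a trigonometric polynomial put
$$\|f\|_*=\sum_k|\hat f(k)|e^{4\pi r|k|_1}.$$
This norm is translation invariant and submultiplicative. It dominates the norm of $\mathcal A$ and, up to constants, every $C^K$ norm.

**Lemma 2.** *There is $\sigma\in(0,1)$ such that for every $n$ there are real trigonometric polynomials $F_0,\dots,F_{n-1}$ with*
$$F_j(m\omega)=\delta_{jm}\quad(0\le j,m<n),\qquad \|F_j\|_*\le e^{Cn^\sigma}.$$

*Proof.* We may assume $n=D^2$ with $D$ a large integer. Let $k$ range over $\{0,\dots,D-1\}^2\times\{0\}^{d-2}$, and put $z_k=e^{2\pi ik\cdot\omega}$. Consider the Lagrange polynomials
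$$P_k(z)=\prod_{k'\ne k}\frac{z-z_{k'}}{z_k-z_{k'}}=\sum_{j<n}p_{kj}z^j .$$
For $m<n$ we have $z^m=\sum_kz_k^mP_k(z)$. Hence the functions
$$F_j(x)=\operatorname{Re}\sum_kp_{kj}e^{2\pi ik\cdot x}$$
take the required values.

The points $k\cdot\omega$ form $D$ orbit segments of length $D$ for the Diophantine rotation by $\omega_1$. So their discrepancy is $O(h)$, where $h=n^{-c}$. The function $\log\max(|1-e^{2\pi i\theta}|,h)$ has integral $O(h)$ and variation $O(\log n)$. Koksma's inequality gives
$$\sum_{k'}\log\max(|z-z_{k'}|,h)=O(nh\log n)\qquad(|z|=1).$$
This bounds the numerator of $P_k$ from above on the unit circle.

For the denominator, only $O(nh)$ factors are smaller than $h$ in modulus, and each is at least $cn^{-\tau}$. The same estimate therefore bounds the denominator from below by $e^{-Cnh\log n}$. Thus $|p_{kj}|\le e^{Cnh\log n}$, and
$$\|F_j\|_*\le n\exp(8\pi r\sqrt n+Cn^{1-c}\log n).\qquad∎$$

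From now on $Q_n$ denotes any quantity of the form $e^{Cn^\sigma}$. We fix $\beta\in(\sigma,1)$ and put
$$\eta_n=e^{-n^\beta},\qquad\text{so that}\qquad\sum_n Q_n\eta_n<\infty .$$
A *segment* is a set $\{x+m\omega:m\in\Lambda\}$, where $\Lambda$ is a finite interval.

**Lemma 3.** *(a) Fix $M\geq1$ and $K\ge0$. Let $S_1,\dots,S_M$ be segments of at most $n$ points, at mutual distances at least $\delta\in(0,1]$. Given real polynomials $p_y$ of degree at most $K$, for $y\in\bigcup S_i$, there is a real trigonometric polynomial $f$ with $K$-jet $p_y$ at each $y$. It depends linearly on the $p_y$, and*
$$\|f\|_*\le Q_n\,\delta^{-(M-1)(2K+1)}\max_y|p_y| .$$

*(b) For a segment $S$ of $n$ points there is a real trigonometric polynomial $\phi_S$ with zero $1$-jets on $S$, with $\|\phi_S\|_*\le Q_n$, and with $\phi_S(x)\ge\operatorname{dist}(x,S)^2$ for all $x$.*

*Proof.* For a segment $S$, let $F_s$ ($s\in S$) be the translated functions of Lemma 2.

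(a) For $s\neq y$, choose a coordinate $j$ with $\|s_j-y_j\|=\|s-y\|$ and put
$$\chi_{s,y}(x)=\operatorname{Re}\frac{e^{2\pi ix_j}-e^{2\pi iy_j}}{e^{2\pi is_j}-e^{2\pi iy_j}}.$$
This function equals $1$ at $s$, vanishes at $y$, and has norm at most $C/\|s-y\|$. For $y\in S_i$ put
$$\tilde F_y=F_y\prod_{j\ne i}\Big(1-\sum_{s\in S_j}F_s\chi_{s,y}\Big).$$
Then $\tilde F_y$ equals $1$ at $y$ and vanishes at the other points of $\bigcup S_j$. Its norm is at most $Q_n\delta^{-(M-1)}$.

Let $P$ be the polynomial of degree $2K+1$ whose $K$-jets at $0$ and $1$ are the constants $0$ and $1$. Every $p$ of degree at most $K$ is the $K$-jet at $0$ of a polynomial $\tilde p$ in $\sin2\pi x_1,\dots,\sin 2\pi x_d$. We can choose $\tilde p$ linearly in $p$, with $\|\tilde p\|_*\le C|p|$. Take
$$f=\sum_yP(\tilde F_y)\,\tilde p_y(\cdot-y).$$

(b) Take
$$\phi_S=4n^2\Big[\Big(1-\sum_sF_s\Big)^2+\sum_sF_s^2\sum_{j=1}^d\sin^2\pi(x_j-s_j)\Big].$$
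It is nonnegative and vanishes on $S$, so its gradient vanishes there too. At any $x$, either $|1-\sum F_s|\ge\frac12$ or some $|F_s|\ge\frac1{2n}$. Both cases give the lower bound. ∎

## 4. Typical potentials

Let $v=v_0+\Xi$. A real trigonometric polynomial $f\neq0$ corresponds to a coefficient vector $(\zeta_k,\zeta'_k)$ of Euclidean length at most $\|f\|_*$. Rotation invariance of the Gaussian law gives:

**(G1)** We can write $v=v'+\xi f$, where $\xi$ is a centered normal variable independent of $v'$, with standard deviation at least $1/\|f\|_*$.

Fix $x$ and an interval $\Lambda$ of length $n$. Applying (G1) with each translated $F_j$ shows that
$$\operatorname{Var}\sum_{m\in\Lambda}a_mv(x+m\omega)\ge Q_n^{-1}\sum_m a_m^2.$$
So the Gaussian vector of potential values has the law of a sum of two independent vectors, one of which has i.i.d. normal entries of variance $Q_n^{-1}$. Hence:

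**(G2)** The law of $(v(x+m\omega))_{m\in\Lambda}$ is a mixture of product measures whose factors have densities at most $Q_n$.

We need a crude form of the Wegner and Minami estimates (compare [M, CGK]).

**Lemma 4.** *Let $H=H_0+\operatorname{diag}(V_1,\dots,V_n)$, with $H_0$ real symmetric and the $V_i$ independent with densities at most $\varrho$. The probability that $H$ has at least $m$ eigenvalues in $[E-\eta,E+\eta]$ is at most $(4\varrho\eta n^{m+1})^m$.*

*Proof.* Let the columns of $U$ be $m$ corresponding orthonormal eigenvectors. By the Cauchy–Binet formula, some set $S$ of $m$ rows has $\det(U_SU_S^T)\ge n^{-m}$. Since $U_SU_S^T\le1$, we get $U_SU_S^T\ge n^{-m}$.

The $S\times S$ block $\Gamma$ of $(H-E-i\eta)^{-1}$ therefore satisfies $\operatorname{Im}\Gamma\ge n^{-m}/(2\eta)$. So $\|\Gamma^{-1}\|\le2\eta n^m$.

By the Schur complement formula, $\Gamma^{-1}-\operatorname{diag}(V_i)_{i\in S}$ depends only on $(V_i)_{i\notin S}$. Given these variables, each $V_i$ with $i\in S$ is confined to an interval of length $4\eta n^m$. Sum over the at most $n^m$ sets $S$. ∎

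Let $\nu_{\ell,j}$ be the average over $x$ of the spectral measure of $H_{[1,\ell]}(x)$ at $\delta_j$. Call $v$ **typical** if it satisfies the following three conditions.

**(T1)** For all large $\ell$, and all $x$ and $E$, the matrix $H_{[1,\ell]}(x)$ has at most $d+1$ eigenvalues in $[E-\eta_\ell,E+\eta_\ell]$.

**(T2)** For each $s<(d-1)/2$ and all large $\ell$, we have $\max_j\|\nu_{\ell,j}\|_{H^s}\le e^{\ell^\beta}$.

**(T3)** For almost every $x$ and all $\ell\geq\ell_0(x)$:

1. For disjoint intervals $\Lambda,\Lambda'\subset\Lambda_{5\ell}$, the spectra of $H_\Lambda(x)$ and $H_{\Lambda'}(x)$ are more than $2\eta_\ell$ apart.
2. The closed $2\eta_\ell$-neighborhood of $\operatorname{spec}H_{\Lambda_\ell\setminus\{0\}}(x)$ has $\mu_{x,\ell}$-measure at most $1/\ell$.
3. Every real unit eigenvector $\varphi$ of $H_{\Lambda_\ell}(x)$ satisfies $|\sum_n\varphi(n)^2\partial_1v(x+n\omega)|\ge\eta_\ell$.

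**Proposition 5.** *Almost surely $v$ is typical. In particular, typical potentials are dense in $\mathcal A$.*

*Proof.* (T1). For large $\ell$, both $\|H_x\|$ and the Lipschitz constant of $v$ are at most $\ell$. Take a net in $\mathbb T^d\times[-\ell-1,\ell+1]$ with mesh $\eta_\ell/\ell$ in $x$ and mesh $\eta_\ell$ in $E$. It has at most $Q_\ell\eta_\ell^{-d-1}$ points.

If (T1) fails at scale $\ell$, then at some net point there are $d+2$ eigenvalues within $3\eta_\ell$ of $E$. By (G2) and Lemma 4, this has total probability at most $Q_\ell\eta_\ell$. Apply the Borel–Cantelli lemma.

(T2). The Fourier transform of $\nu_{\ell,j}$ is $\int u(x,t)\,dx$, where
$$u(x,t)=\langle\delta_j,e^{itH_{[1,\ell]}(x)}\delta_j\rangle.$$
Given $x,y$, put $\delta=\min_{|k|<\ell}\|x-y-k\omega\|$, and suppose $\delta>0$. Lemma 3(a) gives $f$ equal to $1$ on the segment $x+[1,\ell]\omega$ and to $0$ on $y+[1,\ell]\omega$, with $\|f\|_*\le Q_\ell/\delta$.

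Adding $\xi f$ to the potential multiplies $u(x,t)$ by $e^{it\xi}$ and leaves $u(y,t)$ unchanged. By (G1),
$$\big|\mathbb E\,u(x,t)\overline{u(y,t)}\big|\le\exp(-t^2\delta^2/Q_\ell).$$
Integrating over $x$ and $y$ gives
$$\mathbb E|\hat\nu_{\ell,j}(t)|^2\le Q_\ell(1+|t|)^{-d}.$$
Hence $\mathbb E\|\nu_{\ell,j}\|^2_{H^s}\le Q_\ell$ for $s<(d-1)/2$. Apply Markov's inequality and Borel–Cantelli for each rational $s$.

(T3). Fix $x$. Each of the three items fails with probability at most $Q_\ell\eta_\ell$:

- For item 1, use (G2), condition on the potential in $\Lambda$, and apply Lemma 4 with $m=1$ to $\Lambda'$.
- For item 2, use (G2), condition on the potential off the site $0$, and apply (S5) and Markov's inequality.
- For item 3, use (G1) with a function satisfying $f=0$ and $\partial_1f=1$ on $x+\Lambda_\ell\omega$, and $\|f\|_*\le Q_\ell$. Adding $\xi f$ leaves the eigenvectors unchanged and adds $\xi$ to each of the $2\ell+1$ sums.

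Borel–Cantelli and Fubini finish the proof. ∎

**Lemma 6.** *Let $v$ be typical. For an interval $\Lambda$, denote the eigenvalues of $H_\Lambda(x)$ by $E_i$. There is $t_0$ such that for all $\Lambda,x,E$ and all $t\ge t_0$,*
$$\#\{i:|E_i-E|\le e^{-t}\}\le(d+3)(1+2|\Lambda|t^{-1/\beta}).\tag{4.1}$$
*Moreover, given $E_*\in\mathbb R$ and $\varepsilon>0$, there are $\delta\in(0,1)$ and $C$ such that for all $\Lambda$, $x$, $T\ge0$ and complex $z$ with $|z-E_*|<\delta$,*
$$\sum_i\log(|E_i-E_*|+\delta)\le(L(E_*)+\varepsilon)|\Lambda|+C,\tag{4.2}$$
$$\sum_i\log\max(|E_i-z|,e^{-T})\ge(L(E_*)-\varepsilon)|\Lambda|-(d+3)T-C.\tag{4.3}$$

*Proof.* Put $\ell=\lfloor t^{1/\beta}\rfloor$ and $q=\lceil|\Lambda|/\ell\rceil$. Extend $\Lambda$ to the right to a union $\Lambda'$ of $q$ blocks of length $\ell$. The operator $H_\Lambda\oplus H_{\Lambda'\setminus\Lambda}$ differs from the direct sum over the blocks by an operator of rank at most $2q$. By (T1), the count in (4.1) is at most $(d+1)q+2q$. This proves (4.1).

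Inequality (4.2) follows from (S1), (S2) and monotone convergence as $\delta\downarrow0$.

For (4.3), choose $t_1\ge t_0$ with $2(d+3)\int_{t_1}^\infty t^{-1/\beta}dt<\varepsilon/3$. This is possible because $\beta<1$. For $T\ge t_1$,
$$\log\max(u,e^{-T})=\log\max(u,e^{-t_1})-\int_{t_1}^T1_{\{u\le e^{-t}\}}\,dt .$$
By (4.1), the left side of (4.3) is therefore at least
$$\sum_i\log\max(|E_i-z|,e^{-t_1})-(d+3)T-\varepsilon|\Lambda|/3 .$$
This bound also holds trivially for $T<t_1$.

If $\delta$ is small, replacing $z$ by $E_*$ changes each summand by at most $\varepsilon/3$. By (S1) and (S2), the resulting sum divided by $|\Lambda|$ converges uniformly to a limit that is at least $L(E_*)$. ∎

Now let $E_*\in\mathcal O$ and $G=(H_{\Lambda_\ell}(x)-z)^{-1}$. By Cramer's rule,
$$|G(0,\ell)|=\frac{|\det(H_{[-\ell,-1]}(x)-z)|}{|\det(H_{\Lambda_\ell}(x)-z)|},$$
and similarly for $G(0,-\ell)$. Apply Lemma 6 with $\varepsilon=L(E_*)/6$ and $T=\log(1+\|G\|)$. With $\gamma=L(E_*)/2$, we get
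$$|G(0,\pm\ell)|\le Ce^{-\gamma\ell}(1+\|G\|)^{d+3}\qquad\text{for all }x,\ \ell\text{ and }|z-E_*|<\delta.\tag{4.4}$$

### Proof of Theorem B

We prove (a)–(d) for every typical $v$.

**(a)** Let $E_*\in\mathcal O$ and put $\nu_\ell=\int\mu_{x,\ell}\,dx=\nu_{2\ell+1,\ell+1}$. By the resolvent identity and (4.4), the Stieltjes transforms of $\nu$ and $\nu_\ell$ differ by at most $Ce^{-\gamma\ell}|\operatorname{Im}z|^{-d-4}$ when $|z-E_*|<\delta$.

Let $\chi$ be a smooth cutoff supported in $(E_*-\delta/2,E_*+\delta/2)$ and equal to $1$ near $E_*$. The Helffer–Sjöstrand formula gives
$$\Big|\int\chi F\,d(\nu-\nu_\ell)\Big|\le Ce^{-\gamma\ell}\|F\|_{C^{d+5}}.$$
Thus $\|\chi(\nu-\nu_\ell)\|_{H^{-d-6}}\le Ce^{-\gamma\ell}$.

Interpolate between this bound and (T2). For each $s<(d-1)/2$ we obtain
$$\|\chi(\nu_{\ell+1}-\nu_\ell)\|_{H^s}\le Ce^{-c\ell+C\ell^\beta}.$$
This is summable, so $\chi\nu\in H^s$.

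Now $\mathcal N'=\nu$. By (S2), near $E_*$ the distribution $L'$ is a multiple of the Hilbert transform of $\chi\nu$ plus a smooth function. So $\mathcal N,L\in H^{s+1}$ near $E_*$. Sobolev embedding gives the Hölder statement.

**(b)** Let $E_*=\min\Sigma$, let $\ell$ be large, and put $h=\eta_\ell$. Suppose that $H_{\Lambda_\ell}(x)\ge E_*+2h$ for all $x$. By (4.4), every solution at an energy within $h$ of $E_*$ would satisfy
$$|\psi(n)|\le\tfrac14\big(|\psi(n-\ell-1)|+|\psi(n+\ell+1)|\big)\qquad\text{for all } n.$$
No nonzero solution could then be polynomially bounded. This contradicts (S4).

Choose $x_\ell$ minimizing the lowest eigenvalue of $H_{\Lambda_\ell}(x)$, and let $\varphi$ be a corresponding unit eigenvector. The function $x\mapsto\langle\varphi,H_x\varphi\rangle$ has its minimum at $x_\ell$, with value less than $E_*+2h$. Its second derivatives are bounded independently of $\ell$. So it is at most $E_*+3h$ on a ball of radius $c\sqrt h$.

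Since $H_x\ge E_*$, Markov's inequality and Lemma 1 give
$$\mathcal N(E_*+6h)\ge ch^{d/2}/\ell=h^{d/2+o(1)}.$$
As $\mathcal N$ vanishes to the left of $E_*$, (b) follows.

**(c)** Cover the compact set by finitely many intervals on which Lemma 6 holds with $\varepsilon/8$ and on which $L$ varies by at most $\varepsilon/8$. The entries of $A_n$ are, up to sign, determinants $\det(H_\Lambda(x)-E)$ with $n-2\le|\Lambda|\le n$. One of them has $\Lambda=[1,n]$.

For large $n$, (4.2) excludes upward deviations. By (4.3) with $T=\varepsilon n/(2d+6)$, a downward deviation requires an eigenvalue of $H_{[1,n]}(x)$ within $e^{-T}$ of $E$. By (T2) with $s=0$, the set of such $x$ has measure at most
$$\sum_j\nu_{n,j}([E-e^{-T},E+e^{-T}])\le Cne^{n^\beta}e^{-T/2}.$$
This implies (c).

**(d)** We use the two-box argument of [DrK]. Let $x$ satisfy (T3). Let $\psi\neq0$ be a polynomially bounded solution at an energy $E\in\mathcal O$. By (4.4), for large $\ell$ and $|n|\le4\ell$,
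$$\operatorname{dist}(E,\operatorname{spec}H_{n+\Lambda_\ell}(x))\ge\eta_\ell\quad\Longrightarrow\quad|\psi(n)|\le e^{-\gamma\ell/2}.$$
Choose $n_0\in\{0,1\}$ with $\psi(n_0)\ne0$. For all large $\ell$ the hypothesis fails at $n_0$. By (T3.1) it then holds whenever $3\ell\le|n|\le4\ell$. So $\psi$ decays exponentially, and (S4) gives (d). ∎

## 5. Many eigenfunctions at one energy

In this section $v$ is typical. Call $(y,E)$ **regular** if the following three conditions hold.

- The equation $H_y\psi=E\psi$ has an exponentially decaying real solution with $\psi(0)=1$.
- For all large $\ell$, $\|(H_{\Lambda_\ell\setminus\{0\}}(y)-E)^{-1}\|\le e^{\ell^\beta}$.
- The *velocity* $g(y,E)=\sum_n\psi(n)^2\nabla v(y+n\omega)$ is nonzero.

**Lemma 7.** *If $x$ satisfies (T3) and $E\in\mathcal O$ is an atom of $\mu_x$, then $(x,E)$ is regular.*

*Proof.* By the proof of Theorem B(d), there is an eigenfunction with $\psi(0)=1$ and $|\psi(n)|\le Ce^{-c|n|}$. Let $\psi_\ell$ be its restriction to $\Lambda_\ell$. Let $P$ be the spectral projection of $H_{\Lambda_\ell}(x)$ onto the energies within $e^{-c\ell/2}$ of $E$.

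Then $\|(1-P)\psi_\ell\|\le Ce^{-c\ell/2}$. Pairing with $\delta_0$ gives $\|P\delta_0\|\ge(1-o(1))/\|\psi\|$.

By (T3.2), some eigenvalue $E'$ of $H_{\Lambda_\ell}(x)$ within $e^{-c\ell/2}$ of $E$ is more than $2\eta_\ell$ from $\operatorname{spec}H_{\Lambda_\ell\setminus\{0\}}(x)$. This gives the resolvent bound.

The eigenvector $\varphi$ for $E'$ cannot vanish at $0$, so normalize it by $\varphi(0)=1$. Then $\varphi-\psi_\ell$ is supported in $\Lambda_\ell\setminus\{0\}$, and
$$\|(H_{\Lambda_\ell}(x)-E')(\varphi-\psi_\ell)\|\le Ce^{-c\ell/2}.$$
Hence $\|\varphi-\psi_\ell\|\le e^{-c\ell/3}$ for large $\ell$. Since $\|\varphi\|\ge1$, (T3.3) gives $|g(x,E)|\ge\eta_\ell-Ce^{-c\ell/3}>0$. ∎

Call a nonempty finite family of vectors **balanced** if some linear combination of them with strictly positive coefficients vanishes.

**Proposition 8.** *Let $J\subset\mathcal O$ be an open interval with $\nu(J)>0$. There is $E\in J$ such that for every $q$ there are disjoint finite sets $Y_1,\dots,Y_q\subset\mathbb T^d$ with these properties:*

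- *$(y,E)$ is regular for every $y\in Y=\bigcup Y_i$;*
- *each family $(g(y,E))_{y\in Y_i}$ is balanced;*
- *for some $c>0$,*
$$\|y-y'-n\omega\|\ge c(1+|n|)^{-2}\qquad(y\ne y'\in Y,\ n\in\mathbb Z).\tag{5.1}$$

*Proof.* Let $\mathbf m=\mu_x(dE)\,dx$ on $\mathbb T^d\times J$. By Theorem B(d) and Lemma 7, $\mathbf m$ is carried by regular pairs. Let $\varphi_{x,E}$ denote a real unit eigenvector, and put
$$\hat g(x,E)=\sum_n\varphi_{x,E}(n)^2\nabla v(x+n\omega).$$
This function is bounded. At regular pairs it is a positive multiple of $g$.

*Step 1: the velocity has mean zero.* Let $F\in C_c(J)$. Substitute $x\mapsto x-n\omega$ in the $n$-th term below, and use $\sum_n\varphi_{x,E}(-n)^2=1$:
$$\begin{aligned}\int F(E)\hat g\,d\mathbf m&=\sum_n\int\sum_EF(E)\varphi_{x,E}(0)^2\varphi_{x,E}(n)^2\nabla v(x+n\omega)\,dx\\&=\int\langle\delta_0,F(H_x)\delta_0\rangle\nabla v(x)\,dx .\end{aligned}$$
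The product rule and the same substitution give
$$0=\int\nabla\langle\delta_0,H_x^{p+1}\delta_0\rangle\,dx=(p+1)\int\langle\delta_0,H_x^p\delta_0\rangle\nabla v(x)\,dx .$$
Approximating $F$ by polynomials, we conclude that $\int F(E)\hat g\,d\mathbf m=0$.

*Step 2: slicing by energy.* The vector
$$1_{\{E\}}(H_x)\delta_0=\lim_{\eta\to0}\eta^2((H_x-E)^2+\eta^2)^{-1}\delta_0$$
is a Borel function of $(x,E)$. So the set of pairs with $\mu_x(\{E\})>0$ is Borel and has countable sections. On this set we can choose $\varphi_{x,E}$ in a Borel way, by requiring $\varphi_{x,E}(0)>0$.

By the Lusin–Novikov theorem and Lusin's theorem, $\mathbf m$ is carried by countably many disjoint graphs $\{(x,E(x)):x\in X\}$ of regular pairs. Here $X$ is compact, and $E(x)$ and $\varphi_x=\varphi_{x,E(x)}\in\ell^2$ are continuous on $X$.

For $x,x'\in X$ we have
$$(E(x')-E(x))\langle\varphi_x,\varphi_{x'}\rangle=\langle\varphi_x,(H_{x'}-H_x)\varphi_{x'}\rangle .$$
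Therefore, uniformly on $X$,
$$E(x')-E(x)=\hat g(x,E(x))\cdot(x'-x)+o(|x'-x|).$$
By Whitney's extension theorem, $E(\cdot)$ extends to a $C^1$ function whose gradient on $X$ is $\hat g\ne0$.

Apply the coarea formula on each graph and sum. We obtain $\mathbf m=\mathbf m_E(dx)\,dE$, where $\mathbf m_E$ is absolutely continuous with respect to the Hausdorff measure $\mathcal H^{d-1}$.

By Step 1 and the assumption $\nu(J)>0$, we can fix $E\in J$ such that $\mathbf m_E$ is finite and nonzero, is carried by regular points, and satisfies $\int\hat g\,d\mathbf m_E=0$.

*Step 3: choosing the points.* Let $\Gamma$ be the support of the image of $\mathbf m_E$ under $\hat g$. Let $\mathcal V\neq\{0\}$ be its linear span. A linear functional that is nonnegative on $\Gamma$ has mean zero, so it vanishes on $\mathcal V$. Hence $\Gamma$ positively spans $\mathcal V$.

Choose $u_1,\dots,u_p\in\Gamma$ that positively span $\mathcal V$. Every sufficiently close $p$-tuple in $\mathcal V$ also positively spans $\mathcal V$, and so is balanced.

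Fix $y'$. The set of $y$ for which the inequality in (5.1) holds with no $c>0$ is $\mathcal H^{d-1}$-null. Indeed, such a $y$ either lies in the orbit of $y'$ or belongs to infinitely many of the balls $B(y'+n\omega,n^{-2})$, and $\sum_{n\neq0} |n|^{-2(d-1)}<\infty$.

We can therefore choose the $pq$ points one at a time. Each is taken from a set of positive $\mathbf m_E$-measure on which $\hat g\in\mathcal V$ is close to the required $u_i$. At each choice we avoid the null sets attached to the earlier points. ∎

## 6. Placing the eigenfunctions on one orbit

Replace $v$ by $v-E$, so that $E=0$. This preserves typicality. Put $L=L_v(0)>0$. Enumerate $Y$ as $y_1,\dots,y_M$, with eigenfunctions $\psi_j$ and velocities $g_j$. We write $H^u$ for the operator with potential $u$.

Given integers $n_0<\dots<n_{M+1}$, put $I_j=[n_j+1,n_{j+1}-1]$ and $G_j(x)=H^u_{I_j}(x)^{-1}$. The Schur complement of $H^u_{[n_0+1,n_{M+1}-1]}(x)$ onto the sites $n_1,\dots,n_M$ is tridiagonal. Its diagonal and off-diagonal entries are
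$$a_j(x)=u(x+n_j\omega)-G_{j-1}(x)(n_j-1,n_j-1)-G_j(x)(n_j+1,n_j+1),$$
$$b_j(x)=-G_j(x)(n_j+1,n_{j+1}-1)=\pm1/\det H^u_{I_j}(x).$$
We use the second formula also for $j=0$ and $j=M$.

**Proposition 9.** *Let $\lambda_0,\dots,\lambda_M$ be positive integers. For all large $N$ there are integers $n_j$ with $|I_j|=\lambda_jN+O(\sqrt N)$, and a potential $u=u_N$, such that $u_N\to v$ in $\mathcal A$ and:*

*(a) $\|G_j(0)\|\le N^C$ for $0\le j\le M$;*

*(b) $a_j(0)=0$ and $\nabla a_j(0)=g_j$ for $1\le j\le M$;*

*(c) $|b_j(0)|=e^{-L\lambda_jN+o(N)}$ for $0\le j\le M$.*

*Proof.* By (S6), there is $\kappa>0$ such that for large $N$ every segment of $\lfloor\sqrt N\rfloor$ points is $N^{-2\kappa}$-dense. So we can choose $n_0=0$ and the other $n_j$ with the stated spacings and with
$$\|n_j\omega-y_j\|\le N^{-2\kappa}\qquad(1\le j\le M).$$

Choose $\gamma>0$ with $|\psi_j(n)|\le Ce^{-\gamma|n|}$ for all $j$. Put
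$$C_0=2M\tau+2\kappa+2,\qquad \ell=\lceil\gamma^{-1}(2C_0+2)\log N\rceil.$$
Let $W_j=n_j+\Lambda_\ell$ for $1\le j\le M$, and let $W=\bigcup W_j$. By (5.1), the segments $S_j=W_j\omega$ are at mutual distances at least $c\ell^{-2}$. So Lemma 3(a) interpolates $1$-jets on their union at cost $Q_\ell=N^{o(1)}$. Also $e^{\ell^\beta}=N^{o(1)}$.

*Step 1: copying the windows.* By Lemma 3(a), there is $v'$ with $\|v'-v\|_*\le N^{-2\kappa+o(1)}$ such that, for all $j$ and $|m|\le\ell$, the $1$-jet of $v'$ at $(n_j+m)\omega$ equals the $1$-jet of $v$ at $y_j+m\omega$.

*Step 2: removing other resonances.* Let $\phi=\prod_j\phi_{S_j}$. It has zero $1$-jets on $\bigcup S_j$, and $\|\phi\|_*\le N^{o(1)}$. By the Diophantine condition,
$$\phi(n\omega)\ge cN^{-2M\tau}\qquad(n\in[n_0,n_{M+1}]\setminus W).$$
Consider the potentials $v'+s\phi$ with $0\le s\le N^{-2\kappa}$, at the phase $x=0$.

The block of the operator on $I_j\cap W$ does not depend on $s$. By regularity, its inverse has norm at most $e^{\ell^\beta}$. The Schur complement onto $I_j\setminus W$ has the form
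$$Z_j+s\Phi_j=\Phi_j^{1/2}\big(\Phi_j^{-1/2}Z_j\Phi_j^{-1/2}+s\big)\Phi_j^{1/2},$$
where $Z_j$ is symmetric and independent of $s$, and $\Phi_j=\operatorname{diag}(\phi(n\omega))$.

The matrices $\Phi_j^{-1/2}Z_j\Phi_j^{-1/2}$ have $O(N)$ eigenvalues in total. Choose $s$ so that $-s$ is at distance at least $cN^{-1-2\kappa}$ from all of them. Each Schur complement then has an inverse of norm $O(N^{C_0-1})$. For $v''=v'+s\phi$, block inversion gives
$$\|H^{v''}_{I_j}(0)^{-1}\|\le N^{C_0}.$$

*Step 3: exact tuning.* Let $p=(p_1,\dots,p_M)$ be affine polynomials with $\max|p_j|\le N^{-C_0-1}$. Use Lemma 3(a) to choose $f_p$, linear in $p$, with $1$-jet $p_j$ at $n_j\omega$ and zero $1$-jets on the rest of $\bigcup S_j$. Put $u=v''+f_p$.

For large $N$, uniformly in $p$, we have $\|u-v\|_*\le N^{-\kappa}$ and $\|G_j(0)\|\le2N^{C_0}$. This proves (a).

Define
$$\theta_j=\delta_{n_j}-G_{j-1}(0)\delta_{n_j-1}-G_j(0)\delta_{n_j+1}.$$
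Then $H_{u,0}\theta_j=0$ on $I_{j-1}\cup I_j$. From the definition of $a_j$,
$$a_j(0)=u(n_j\omega)+\theta_j(n_j-1)+\theta_j(n_j+1),\qquad\nabla a_j(0)=\sum_n\theta_j(n)^2\nabla u(n\omega).$$

Let $\tilde\psi_j=1_{W_j}\psi_j(\cdot-n_j)$. By Step 1, the vector $H_{u,0}\tilde\psi_j$ has norm $O(e^{-\gamma\ell})$ away from the site $n_j$. The difference $\theta_j-\tilde\psi_j$ is supported in $I_{j-1}\cup I_j$. Hence
$$\|\theta_j-\tilde\psi_j\|\le CN^{C_0}e^{-\gamma\ell}\le CN^{-C_0-2}.$$

Since $v(y_j)+\psi_j(-1)+\psi_j(1)=0$, the $1$-jet of $a_j$ at $0$ is
$$g_j\cdot x+p_j+R_j(p),$$
where $R_j$ is continuous and $|R_j(p)|\le CN^{-C_0-2}$. Brouwer's theorem gives $p$ with $p=-R(p)$. This proves (b).

*Step 4: the couplings.* Let $E_i$ and $E_i'$ be the ordered eigenvalues of $H^v_{I_j}(0)$ and $H^u_{I_j}(0)$. Then $|E_i-E_i'|\le N^{-\kappa}$. By (4.2),
$$\sum_i\log|E_i'|\le L|I_j|+o(N).$$

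For the lower bound take $T=\frac\kappa2\log N$. By (4.1), only $o(N/\log N)$ indices have $|E_i|\le e^{-T}$. For these indices, (a) gives $\log|E_i'|\ge-C\log N$. For all other indices, $\log|E_i'|\ge\log|E_i|-o(1)$. So (4.3) gives
$$\sum_i\log|E_i'|\ge L|I_j|-o(N).$$
This proves (c). ∎

## 7. Making an eigenvalue flat

Fix $K\ge2$. Let $\mathcal J$ be the ring of real polynomials in $x\in\mathbb R^d$ modulo terms of degree greater than $K$. The norm $|\cdot|$ is submultiplicative on $\mathcal J$. Let $D_k$ be the dimension of the space of homogeneous polynomials of degree $k$, and put
$$q=1+D_2+\dots+D_K.$$

**Lemma 10.** *Suppose $g_1,\dots,g_M\in\mathbb R^d$ is a concatenation of $q$ balanced blocks. There are positive integers $\lambda_1,\dots,\lambda_{M-1}$ and $B$ such that the following holds for all small $\varepsilon>0$.*

*Let $\mathbf H$ be a symmetric tridiagonal $M\times M$ matrix over $\mathcal J$, with diagonal entries $a_j$ and off-diagonal entries $b_j$. Assume that $a_j$ has $1$-jet $g_j\cdot x$, and that*
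$$|a_j|\le\varepsilon^{-1},\qquad|b_j/b_j(0)|\le\varepsilon^{-1},\qquad\varepsilon^{\lambda_j+1}\le|b_j(0)|\le\varepsilon^{\lambda_j-1}.$$
*Then there are a diagonal matrix $\mathbf D$ over $\mathcal J$ with entries of norm $O(\varepsilon)$, and a vector $\Psi\in\mathcal J^M$, such that*
$$(\mathbf H+\mathbf D)\Psi=0,\qquad\Psi_1=1,\qquad|\Psi_j|\le\varepsilon^{-B}.$$

*Proof.* We eliminate the sites $2,\dots,M$ one at a time by Schur complementation. A *correction* is an addition of norm $O(\varepsilon)$ to the diagonal entry of a surviving site. It has the same effect as the same addition to the original matrix. The matrix $\mathbf D$ will be the sum of all corrections.

Call the first site of each block its *head*. We first eliminate all non-heads, from left to right. We then eliminate all heads other than site $1$, from left to right. If $j$ is the $i$-th site in this order, we set $\lambda_{j-1}=m_i$. The integers $m_1<m_2<\cdots$ are chosen recursively below.

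After $i$ eliminations we maintain two properties. They involve constants $1=B_0\le B_1\le\cdots$, where $B_i$ depends only on $K$ and $m_1,\dots,m_i$.

**(I1)** All diagonal entries vanish at $x=0$ and have norm at most $\varepsilon^{-B_i}$.

**(I2)** For $i'>i$, the entry $b$ joining the $i'$-th site in the order to its current left neighbor satisfies
$$|b/b(0)|\le\varepsilon^{-B_i},\qquad\varepsilon^{m_{i'}+B_i}\le|b(0)|\le\varepsilon^{m_{i'}-B_i}.$$

*The $i$-th elimination.* Put $R=B_{i-1}+K+1$. Let $h$ be the diagonal entry of the site to be eliminated, possibly after a correction by a linear form. Let $h_1$ be the linear part of $h$. Let $b$ and $b'$ be the entries joining the site to its left and right neighbors, with $b'=0$ if there is no right neighbor.

Suppose we are given $1\le k\le K$ and a real number $w$ with $\varepsilon^R\le|w|\le\varepsilon^{-R}$, where $w>0$ if $k$ is odd.

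**Claim.** *Using corrections, we can eliminate the site so that (I1) and (I2) persist, the diagonal entry of the left neighbor changes by*
$$w\,h_1^k+(\text{terms of degree}>k),\tag{7.1}$$
*and all other surviving diagonal entries are unchanged.*

To prove the claim, choose a real $\Delta$ with $\Delta^{k+1}=b(0)^2/w$. If $m_i$ is large in terms of $R$, then
$$\varepsilon^{2m_i+3R}\le|\Delta|\le\varepsilon^{(2m_i-3R)/(K+1)}\le\varepsilon .$$
Correct $h$ to $h-\Delta$, which is invertible in $\mathcal J$, and eliminate the site. The left neighbor gains
$$\frac{b^2}{\Delta-h}=w\Big(\frac b{b(0)}\Big)^2\sum_{n=0}^K\Delta^{k-n}h^n .$$
The terms with $n<k$ have total norm at most $K\varepsilon^{-(K+3)R}|\Delta|$. This is at most $\varepsilon$ if $m_i$ is large in terms of $R$, so we remove these terms by a correction. Since $h(0)=0$, the remaining terms have the form (7.1).

Next, $|(\Delta-h)^{-1}|\le\varepsilon^{-R'}$, where $R'$ depends only on $K,R,m_i$. The right neighbor, if there is one, gains $b'^2/(\Delta-h)$. By (I2), this has norm at most $\varepsilon^{2m_{i+1}-4R-R'}$. That is at most $\varepsilon$ if $m_{i+1}$ is large enough, so we remove it by a correction too.

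The new entry joining the two neighbors is $bb'/(\Delta-h)$. Its value at $0$ is $b'(0)\cdot b(0)/\Delta$. The ratio $|b(0)/\Delta|$ lies between two powers of $\varepsilon$ that depend only on $K,R,m_i$. The new entry divided by its value at $0$ has norm at most $\varepsilon^{-2R-R'}$. So (I1) and (I2) hold with a suitable $B_i$, and the claim is proved.

The requirements on $m_i$ and $B_i$ do not depend on $k$, $w$, $\varepsilon$ or $\mathbf H$. These numbers can therefore be fixed in advance.

*Removing the linear terms.* Consider a block with head $j_0$ and relation $\sum w_jg_j=0$, where all $w_j>0$. When a non-head $j$ of this block is eliminated, its left neighbor is $j_0$ and its diagonal entry is still $a_j$. Apply the claim with $k=1$ and $w=w_j/w_{j_0}$.

After all non-heads are eliminated, the $q$ heads remain. Each has a diagonal entry with zero $1$-jet.

*Removing the terms of degree $k=2,\dots,K$.* From now on the left neighbor of the eliminated site is always site $1$. Powers of linear forms span the homogeneous polynomials. So we can fix vectors $\xi_1,\dots,\xi_{D_k}$ such that the $(\xi_n\cdot x)^k$ form a basis in degree $k$.

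Suppose that after $i_0$ eliminations the entry at site $1$ has no terms of degree less than $k$. Write its part of degree $k$ as $-\sum_n\alpha_n(\xi_n\cdot x)^k$. By (I1), $|\alpha_n|\le\varepsilon^{-B_{i_0}-1}$.

We use the next $D_k$ heads, one for each $n$. At the step for $n$, choose real $w$ and $t$ with
$$|w|=\varepsilon^{-R},\qquad wt^k=\alpha_n,\qquad w>0\text{ if }k\text{ is odd}.$$
Then $|t|^k\le\varepsilon^K$, so $|t|\le\varepsilon$. Add the correction $t\,\xi_n\cdot x$ to the head being eliminated. Its linear part was zero, so now $h_1=t\,\xi_n\cdot x$. By (7.1), site $1$ gains $\alpha_n(\xi_n\cdot x)^k$ plus terms of higher degree. After these $D_k$ steps, its entry has no terms of degree at most $k$.

At the end, the matrix is the $1\times1$ zero matrix over $\mathcal J$. Put $\Psi_1=1$ and undo the eliminations by
$$\Psi_j=\frac{b\Psi_{\rm left}+b'\Psi_{\rm right}}{\Delta-h}.$$
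This gives a kernel vector with $|\Psi_j|\le\varepsilon^{-B}$, where $B$ depends only on $K$ and the $m_i$. ∎

## 8. Proof of Theorem A

**Proposition 11.** *Let $v$ be typical, let $J\subset\mathcal O_v$ be an open interval with $\nu_v(J)>0$, and let $K\ge2$. There are $E\in J$, potentials $\tilde v_N\to v$ in $\mathcal A$, and numbers $\rho_N\downarrow0$ such that, for large $N$,*
$$\nu_{\tilde v_N}\big((E-2\rho_N^K,E+2\rho_N^K)\big)\ge\rho_N^{d+1}.$$

*Proof.* We make the following choices, in order.

1. Take $q$ as in Section 7, and take $E$ and $Y_1,\dots,Y_q$ from Proposition 8. Normalize $E=0$ and enumerate $Y$ block by block.
2. Take $\lambda_1,\dots,\lambda_{M-1}$ and $B$ from Lemma 10.
3. Put $\lambda_0=\lambda_M=(K+1)(B+2)$.
4. For large $N$, take $u$ and $n_j$ from Proposition 9. Put $\varepsilon=e^{-LN}$ and $\rho=\varepsilon^{B+2}$.

By Proposition 9(a) and the Neumann series, the $K$-jets at $0$ of $a_j$ and of the entries of $G_j$ have norm at most $N^C$. The same holds for $b_j/b_j(0)$, because
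$$\nabla\log|b_j|=-\operatorname{tr}(G_j\nabla H^u_{I_j}).$$
Together with parts (b) and (c) of Proposition 9, this shows that the jets of $a_j$ and $b_j$ satisfy the hypotheses of Lemma 10. We obtain $\mathbf D$ and $\Psi_1,\dots,\Psi_M$.

Apply Lemma 3(a) to the single segment $[n_0,n_{M+1}]\omega$. It gives $f$ with $K$-jet $\mathbf D_{jj}$ at $n_j\omega$ for $1\le j\le M$, and with zero $K$-jets at the other points of the segment. Moreover,
$$\|f\|_*\le e^{CN^\sigma}e^{-LN}\to0 .$$
Put $\tilde v_N=u+f$. Then $\tilde v_N\to v$ in $\mathcal A$.

Set $\Psi_0=\Psi_{M+1}=0$. Define $\Psi:\mathbb Z\to\mathcal J$, supported in $(n_0,n_{M+1})$, by
$$\Psi(n_j)=\Psi_j,\qquad\Psi|_{I_j}=-G_j\big(\Psi_j\delta_{n_j+1}+\Psi_{j+1}\delta_{n_{j+1}-1}\big).$$
Then $\sum_n|\Psi(n)|\le\varepsilon^{-B-1}$. Regard each $\Psi(n)$ as a polynomial of degree at most $K$, and let $\Psi_x\in\ell^2(\mathbb Z)$ be the vector of their values at $x$. Since $\Psi_x(n_1)=1$, we have $\|\Psi_x\|\ge1$.

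For $n_0<n<n_{M+1}$, the function $x\mapsto(H_{\tilde v_N,x}\Psi_x)(n)$ has zero $K$-jet at $0$. On the intervals $I_j$ this follows from the definition of $\Psi$. At $n_1,\dots,n_M$ it is the equation $(\mathbf H+\mathbf D)\Psi=0$.

At $n_0$ and $n_{M+1}$, this function equals $b_0\Psi_1$ and $b_M\Psi_M$ respectively, with the products taken in $\mathcal J$. At all other sites it vanishes.

The $C^{K+1}$ norms of $\tilde v_N$ are bounded. So for $|x|\le\rho$ and large $N$, Taylor's theorem gives
$$\|H_{\tilde v_N,x}\Psi_x\|\le C\varepsilon^{-B-1}\rho^{K+1}+2\varepsilon^{\lambda_0-B-1}\le C\varepsilon\rho^K\le\rho^K .$$
Hence at least three quarters of the spectral mass of $\Psi_x$ lies in $(-2\rho^K,2\rho^K)$. By Lemma 1, this interval has $\nu_{\tilde v_N}$-measure at least $c\rho^d/N\ge\rho^{d+1}$. ∎

*Proof of Theorem A.* Call an open interval $I$ *$p$-heavy* for $v$ if
$$|I|<1/p\qquad\text{and}\qquad\nu_v(I)>|I|^{1/p}.$$
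For $p\in\mathbb N$ and a bounded open interval $J$ with rational endpoints, put
$$U_{J,p}=\{v: J\text{ contains a }p\text{-heavy interval}\},$$
$$Z_J=\{v:\nu_v(J)>0\text{ and }\min_{\bar J}L_v>0\}.$$
Both sets are open, by (S1) and (S3). Typical potentials are dense in $Z_J$. Proposition 11 with $K=(d+2)p$ then shows that $U_{J,p}\cap Z_J$ is dense in $Z_J$. Therefore
$$\mathcal R=\bigcap_{J,p}\big(U_{J,p}\cup(\mathcal A\setminus\overline{Z_J})\big)$$
is a dense $G_\delta$ set.

Let $v\in\mathcal R$. Every neighborhood of a point of $\Sigma\cap\mathcal O$ contains a $p$-heavy interval, and every heavy interval meets $\Sigma$. So the union of the $p$-heavy intervals meets $\Sigma\cap\mathcal O$ in a relatively open dense set.

The space $\Sigma\cap\mathcal O$ is locally compact. By Baire's theorem, the energies $E$ lying in all these unions form a dense $G_\delta$ subset of it. For such $E$ there are $h_p\to0$ with
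$$\nu((E-h_p,E+h_p))>h_p^{1/p}.\tag{8.1}$$
This proves the assertion about $\mathcal N$.

Suppose the assertion about $L$ fails at $E$ for some $\alpha$. We may assume $\alpha<1$. Since $L$ is continuous and grows logarithmically, we then have $|L(E')-L(E)|\le C|E'-E|^\alpha$ for all real $E'$.

By (S2), $L(E+ih)$ is the Poisson integral of $L|_{\mathbb R}$. Hence $L(E+ih)-L(E)\le Ch^\alpha$. On the other hand, (S2) also gives
$$L(E+ih)-L(E)=\frac12\int\log\Big(1+\frac{h^2}{(E'-E)^2}\Big)d\nu(E')\ge\frac{\log2}2\,\nu((E-h,E+h)).$$
This contradicts (8.1). ∎
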